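\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\T{{\mathbf T}}
\def\O{\mathcal O}
\def\F{\mathcal F}
\def\Res{\mathcal R}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spec}{spec}
\numberwithin{equation}{section}

\begin{document}

\title[Infinite cascades for Hartree equations]{Infinite energy cascades
for Hartree equations with an analytic kernel}
\author{Claude}
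\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hartree equation on the square torus, in dimension at least
two. For a dense set of real analytic kernels, we construct smooth
solutions whose $H^s$ norm tends to infinity for every $s>1$. The initial
data can be taken arbitrarily close in $C^\infty$ to any plane wave,
including zero. These solutions converge in $H^1$ to a free evolution
which has no further Sobolev regularity. The proof rests on an explicit
orbit of the resonant system. Along this orbit, the modes which carry the
energy create no potential, and are moved by auxiliary modes of
arbitrarily small mass.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We are interested in the large time behavior of the solutions to
\begin{equation}\label{eq:hartree}
  i\partial_t u+\Delta u=\left(K\ast|u|^2\right)u,\qquad
  u_{\mid t=0}=u_0,\qquad x\in\T^d=(\R/2\pi\Z)^d,
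\end{equation}
where $\T^d$ carries the normalized Lebesgue measure.

\begin{hyp}\label{hyp:K}
The kernel $K$ is real-valued, even, and belongs to $C^\infty(\T^d)$.
\end{hyp}

For every integer $N\ge0$, we have
\begin{equation}\label{eq:trilinear}
  \|(K\ast(u\overline v))w\|_{H^N}\le
  C_N\|K\|_{C^N}\|u\|_{L^2}\|v\|_{L^2}\|w\|_{H^N}.
\end{equation}
Since the $L^2$ norm is conserved, \eqref{eq:hartree} is globally
well-posed in $L^2$, and smooth data yield smooth solutions. The energy
\[
  E=\|\nabla u\|_{L^2}^2+\frac12\int_{\T^d}\left(K\ast|u|^2\right)|u|^2
\]
is conserved too, so the $H^1$ norm remains bounded. Bourgain
\cite{Bo00} asked whether the higher Sobolev norms of a solution to a
periodic nonlinear Schr\"odinger equation can be unbounded. For the local
cubic equation on $\T^2$, which corresponds formally to $K=\delta$, this
was recently answered by Chen \cite{Ch1,Ch2}. We address the opposite
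situation, where $K$ is smooth, and the interaction between two distant
frequencies is smaller than any negative power of their distance.

\subsection{Free states}

We denote by $\spec f\subset\Z^d$ the support of the Fourier coefficients
of $f$. The mean of $K$ only multiplies $u$ by the factor
$\exp(-it\widehat K(0)\|u_0\|_{L^2}^2)$, so it plays no role in the proofs.

\begin{definition}
A \emph{finite kernel} is a real-valued, even trigonometric polynomial
with zero mean. If $K$ is a finite kernel, a trigonometric polynomial $f$
is a \emph{free state} for $K$ if
\[
  (\spec f-\spec f)\cap\spec K=\emptyset .
\]
\end{definition}

In that case $K\ast|e^{it\Delta}f|^2=0$, and $e^{it\Delta}f$ solves
\eqref{eq:hartree}. A plane wave $Ae^{in\cdot x}$, with $A\in\C$ and
$n\in\Z^d$, is a free state for every finite kernel.

\subsection{Main result}

\begin{theorem}\label{theo:main}
Let $d\ge2$. Let $K_0$ be a real-valued, even trigonometric polynomial,
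and $(\eps_k)_{k\in\Z^d}$ be positive numbers. There exists a real
analytic kernel $K$ satisfying Assumption~\ref{hyp:K}, with
\[
  |\widehat K(k)-\widehat K_0(k)|\le\eps_k,\quad\forall k\in\Z^d,
\]
such that the following holds. Every $C^\infty$ neighborhood of every
plane wave (including zero) contains a function $u_0$ for which the
solution to \eqref{eq:hartree} satisfies
\begin{equation}\label{eq:growth}
  \lim_{t\to+\infty}\|u(t)\|_{H^s}=+\infty,\quad\forall s>1.
\end{equation}
More precisely, there exists $u_+\in H^1\setminus\bigcup_{s>1}H^s$ such that
\begin{equation}\label{eq:scatt}
  \lim_{t\to+\infty}\left\|u(t)-
  e^{-it\widehat K(0)\|u_0\|_{L^2}^2}\,e^{it\Delta}u_+\right\|_{H^1}=0.
\end{equation}
\end{theorem}

The kernels provided by Theorem~\ref{theo:main} are dense, for the
$C^\infty$ topology, among those satisfying Assumption~\ref{hyp:K}. Some
of them are positive functions, and some are negative. For generic
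kernels, we infer a finite time statement.

\begin{corollary}\label{cor:generic}
Let $d\ge2$. The kernels satisfying Assumption~\ref{hyp:K} contain a dense
$G_\delta$ set of kernels with the following property. For every $s>1$,
and every $C^\infty$ neighborhood $\mathcal U$ of a plane wave,
\[
  \sup_{u_0\in\mathcal U}\ \sup_{t\ge0}\|u(t)\|_{H^s}=+\infty.
\]
\end{corollary}

\subsection{Comments}

\subsubsection*{The results}

The equation is autonomous, Hamiltonian and translation invariant, and the
Laplacian is not modified. The kernel $K-K_0$ can be as small and as
regular as we wish. A single smooth solution works for all $s>1$, which is
the largest range allowed by the conservation laws. The divergence in
\eqref{eq:growth} holds as a limit, and not only along a sequence of times.

The kernel is constructed together with the solutions. We do not prove
\eqref{eq:growth} for a kernel given in advance, such as a Gaussian, and we
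give no growth rate. The case $d=1$ is not covered.

\subsubsection*{Comparison with related works}

For the Hartree equation on $\T^2$, Sohinger \cite{So12} proved polynomial
upper bounds for the Sobolev norms. Giuliani, Guardia, Mart\'in and
Pasquali \cite{GGMP} constructed exchanges of energy between finitely many
modes, on finite time intervals. These exchanges do not make Sobolev norms
grow, and growth for generic kernels is raised as a further problem in
\cite[\S1.2]{GGMP}. To our knowledge, no unbounded orbit was known for
\eqref{eq:hartree} with a smooth kernel.

For the local cubic equation on $\T^2$, arbitrarily large but finite growth
is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}; see
also \cite{GK15}. We use their idea of arranging resonant rectangles in
generations. Unbounded orbits were obtained by Bourgain \cite{Bo96} for
specially designed one-dimensional equations, and by Hani \cite{Ha14} for
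cubic nonlinearities from which strongly nonresonant terms are removed.
They also exist on $\R\times\T^2$ \cite{HPTV}, and for a linear equation
on $\T^2$ with a decaying potential \cite{Cha}.

The closest works are those of Chen. In \cite{Ch1}, for each $s>1$, he
constructs a solution to the local cubic equation on $\T^2$ with datum in
$H^s$, whose $H^s$ norm tends to infinity. In \cite{Ch2}, he announces
smooth solutions satisfying \eqref{eq:growth}, with sharp polynomial rates.
Our induction has the same outline as his: each finite stage converges
exponentially to an exact solution, a new cascade is built on this limit,
and the decaying difference is then restored. The frequencies $(1+i)^ji^l$,
the use of many levels to reduce the cost in the initial datum, and the
realization of time dependent couplings by auxiliary modes also appear in
\cite{Ch2}. His arguments rely on the integrability of the local cubic
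equation on the circle, and on couplings which do not decay with the
frequency. Neither feature is available for \eqref{eq:hartree}.

The new ingredient here is the orbit described in
Proposition~\ref{prop:orbit}. Three formulas behind it come from physics:
the cancellation between two emitters \cite{Di54}, the hyperbolic secant
pulse \cite{MH69}, and perfect state transfer along a chain \cite{CDEL}.
Modifying the equation at each stage is in the spirit of Anosov and Katok
\cite{AK70}. Finally, we split the solution into components which share one
potential, and whose cross terms are removed by separation in frequency.
This technique is used for coherent states in \cite{Ca12}. Here the
separation is arithmetic, and the cross terms vanish exactly.

\subsubsection*{Notations}

We identify a function with the sequence of its Fourier coefficients, and
$\R^2$ with $\C$, so that $n\cdot m=\RE(n\overline m)$ and $\Z^2=\Z[i]$.
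We write $\langle n\rangle=\sqrt{1+|n|^2}$ and
$\|f\|_{H^s}^2=\sum\langle n\rangle^{2s}|f_n|^2$. Derivatives of nonlinear
maps are taken in the real sense.

\section{Formal derivation}

\subsection{The general strategy}

Let $K$ be a finite kernel, and set $a=e^{-it\Delta}u$. Then
\eqref{eq:hartree} becomes
\begin{equation}\label{eq:a}
  \dot a=\F_K(t,a):=-ie^{-it\Delta}
  \left[\left(K\ast|e^{it\Delta}a|^2\right)e^{it\Delta}a\right],
\end{equation}
that is,
\[
  i\dot a_n=\sum_{k,m}\widehat K(k)\,a_{n-k}\,a_{m+k}\overline{a_m}\,
  e^{2it(n-k-m)\cdot k}.
\]
By \eqref{eq:trilinear}, $\F_K(t,\cdot)$ is a cubic map on each $H^N$,
bounded uniformly in $t$. It is strongly continuous and $2\pi$-periodic in
$t$. We denote its mean by $\Res_K$. The \emph{resonant system}
$\dot a=\Res_K(a)$ reads
\begin{equation}\label{eq:res}
  i\dot a_n=\sum_{k}\widehat K(k)\,a_{n-k}
  \sum_{m:\ (n-k-m)\cdot k=0}a_{m+k}\overline{a_m}.
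\end{equation}
It conserves the $L^2$ norm, and it describes the dynamics for the kernel
$cK$, $0<c\ll1$, on the time scale $1/c$.

We shall add to the kernel infinitely many small pieces, each of which
produces one finite cascade. Since the final kernel is smooth, a cascade at
high frequency is extremely slow. A persistent potential left by an earlier
cascade could detune it. We therefore require every cascade to converge to
a free state, which creates no potential. The building block is the
following.

\begin{proposition}\label{prop:orbit}
There exists $C>0$ such that for every large integer $g$, we can find
\begin{itemize}
\item finite sets $\Lambda\subset\Z^2$ and $S=-S\subset\Z^2\setminus\{0\}$,
with at most $Cg^2$ pairs $(m,k)$ such that $k\in S$ and $m,m+k\in\Lambda$;
\item a number $R\le e^{C\sqrt g}$, and a set $\Lambda_0\subset\Lambda$ of
eight points of modulus at most $8R$;
\item a point $n_*\in\Lambda$ with $|n_*|\ge2^{1+g/2}$, and a sequence
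$\chi$ supported in $\Lambda$,
\end{itemize}
with the following property. For all $A,\rho>0$, there exist a finite
kernel on $\T^2$ with spectrum in $S$, and a solution $\ba(t)$ to
\eqref{eq:res} for this kernel, supported in $\Lambda$, which converges
exponentially to a free state $\ba(\infty)$ as $t\to+\infty$, with
\[
  \ba(0)=A\mathbf 1_{\Lambda_0}+\sqrt\rho\,\chi,\qquad
  |\ba_{n_*}(\infty)|=A2^{-g/2}.
\]
\end{proposition}

For small $\rho$, the initial $H^N$ norm is at most $Ae^{C_N\sqrt g}$, while
the final $H^s$ norm is at least $A2^{(s-1)g/2}$. This gap is what allows
smooth data and all $s>1$. Proposition~\ref{prop:orbit} is proved in
Sections~\ref{sec:freq} and~\ref{sec:orbit}. We pass to the full equation
in Sections~\ref{sec:halfline}--\ref{sec:end}.

\subsection{Ladders and networks}

A \emph{ladder} with \emph{step} $k\in\Z^2\setminus\{0\}$ is a set
\[
  \Gamma=\{p+\ell k\ ;\ p\in P,\ \ell\in I\},
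\]
where $I=\{0,1\}$ or $I=\{-1,0,1\}$, and $P\subset\Z^2$ is a nonempty
finite set on which $p\cdot k$ is constant. Its \emph{rows} are the sets
$\{p+\ell k\,;\,\ell\in I\}$, and its \emph{edges} are the pairs of
consecutive points in a row. Its \emph{rails} are the lines orthogonal to
$k$ which contain the sets $P+\ell k$. We put $\sigma_\Gamma=1$ if
$I=\{0,1\}$, and $\sigma_\Gamma=\sqrt2$ otherwise.

\begin{definition}
A \emph{network} is a finite set $\Lambda\subset\Z^2$, with a finite family
of ladders contained in $\Lambda$, no two of which share an edge. Denoting
by $S$ the set of the steps and of their opposites, we require:
\begin{enumerate}
\item[(N1)] two points of $\Lambda$ whose difference lies in $S$ form an edge;
\item[(N2)] a rail of a ladder $\Gamma$ contains no point of
$\Lambda\setminus\Gamma$.
\end{enumerate}
\end{definition}

We write $n\sim n'$ when $\{n,n'\}$ is an edge. If this edge belongs to
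$\Gamma$, its \emph{current} is
\[
  J(n,n')=\sum_m a_{m+n-n'}\overline{a_m},
\]
where $m$ runs over the points of $\Gamma$ on the rail through $n'$.

\begin{lemma}\label{lem:closure}
Let $\Lambda$ be a network, and $K$ be a finite kernel with spectrum in $S$.
A function $a(t)$ supported in $\Lambda$ solves \eqref{eq:res} if and only if
\begin{equation}\label{eq:net}
  i\dot a_n=\sum_{n'\sim n}\widehat K(n-n')J(n,n')a_{n'},
  \quad\forall n\in\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
In a nonzero term of \eqref{eq:res}, the points $m$, $m+k$ and $n'=n-k$ lie
in $\Lambda$. By (N1), $\{m,m+k\}$ is an edge of some ladder $\Gamma$. Since
$(n'-m)\cdot k=0$, the point $n'$ lies on the rail through $m$, so
$n'\in\Gamma$ by (N2). Therefore $n\in\Gamma$ and $n\sim n'$. By (N2) again,
the sum over $m$ is $J(n,n')$.
\end{proof}

\section{Construction of the frequency set}\label{sec:freq}

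\subsection{The primary network}

Fix $g\ge2$, and set $M=2g-1$, $\xi=2+i$ and $z_j=5(1+i)^j$. The argument
of $z_j$ is a multiple of $\pi/4$, while that of $\xi$ is not. Hence
\begin{equation}\label{eq:xi}
  0<|\RE(2\xi/z_j)|<1,\qquad|\xi|<|z_j|.
\end{equation}
We shall choose Gaussian integers with a common modulus $R$, called
\emph{frames}:
\[
  \nu_j\quad(0\le j<g),\qquad
  \nu_{j,r}\quad(0\le j<g,\ 2j+2\le r\le M).
\]
We also write $\nu_{j,2j+1}=\nu_j$.

The \emph{primary points} are of two kinds. Each of them has a
\emph{generation}, between $0$ and $M$, and a \emph{weight} $w_n>0$. First,
for $0\le j<g$, we take the two $3\times3$ grids
\[
  \bigl(\pm\xi+(y_1+iy_2)z_j\bigr)\nu_j,\qquad y_1,y_2\in\{-1,0,1\},
\]
with the following data:
\[
\begin{array}{l|c|c}
 &\text{generation}&\text{weight}\\ \hline
 \text{midpoints }(|y_1|+|y_2|=1)&2j&2^{-j/2}\\
 \text{corners }(|y_1|=|y_2|=1)&2j+1&2^{-(j+1)/2}\\
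 \text{center }(y_1=y_2=0)&2j+1&2^{(1-j)/2}
\end{array}
\]
Second, for $2j+2\le r\le M$, we take the points $\pm\xi\nu_{j,r}$, with
generation $r$ and weight $2^{(1-j)/2}$. By \eqref{eq:xi}, each primary
point has the form $\zeta\nu$, where $\nu$ is a frame and $\zeta\ne0$. The
coefficients $\zeta$ attached to a given frame are distinct.

The \emph{primary ladders} are also of two kinds, and each has a
\emph{level}. Each grid is a ladder with three rows, step $z_j\nu_j$ and
level $2j$. The other ones are the \emph{rotation ladders}
\[
  \{\pm\zeta\nu,\pm\zeta\nu'\},\qquad
  k=\zeta(\nu'-\nu),\quad P=\{\zeta\nu,-\zeta\nu'\},\quad I=\{0,1\},
\]
for the following values of the parameters:
\begin{itemize}
\item $(\nu,\nu')=(\nu_j,\nu_{j+1})$ with $0\le j\le g-2$, and
$\zeta=\xi+i^lz_{j+1}$ with $0\le l\le3$; the level is $2j+1$;
\item $(\nu,\nu')=(\nu_{j,r},\nu_{j,r+1})$ with $2j+1\le r<M$, and
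$\zeta=\xi$; the level is $r$.
\end{itemize}
These are ladders because $|\nu|=|\nu'|$. The first family joins the corners
in the frame $\nu_j$ to the midpoints in the frame $\nu_{j+1}$. The second
family moves the centers along a circle, at each later generation.

The edges of a ladder of level $r$ join the generations $r$ and $r+1$. The
weights have been chosen so that two identities hold.
\begin{enumerate}
\item[(W1)] Let $n$ have generation $r$, and let $r'=r\pm1\in[0,M]$. Then
$\sum w_{n'}/\sigma_\Gamma=w_n$, where the sum is over the points
$n'\sim n$ of generation $r'$, and $\Gamma$ is the ladder of the edge
$\{n,n'\}$.
\item[(W2)] Consider the edges of a primary ladder from one rail to the
next. The sum of $w_nw_{n'}$ over those along which the generation
increases equals the sum over those along which it decreases.
\end{enumerate}
Indeed, a rotation ladder has four equal weights, and two edges of opposite
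types. In a grid, after multiplication by $2^{j/2}$, the rows carry the
weights $(1,\sqrt2,1)$ once and $(1/\sqrt2,1,1/\sqrt2)$ twice. Since
$\sigma_\Gamma=\sqrt2$, this gives (W1), and (W2) reads
$\sqrt2=2\cdot(1/\sqrt2)$.

\begin{lemma}\label{lem:primary}
For $g$ large, the frames can be chosen with $R\le e^{C\sqrt g}$, so that
the primary points are distinct and form a network with the primary
ladders. Moreover, the steps of these ladders are distinct up to sign,
except for the two grids in the same frame.
\end{lemma}

\begin{proof}
Fix fourteen primes congruent to $1$ modulo $4$, and let $R^2$ be their
product raised to the power $\lceil\sqrt g\rceil$. Then
$R\le e^{C\sqrt g}$, and the set $\mathcal C$ of Gaussian integers of
modulus $R$ has $4(\lceil\sqrt g\rceil+1)^{14}\ge g^7$ elements. We choose
the frames independently and uniformly in $\mathcal C$. There are
$\O(g^2)$ points and $\O(g^2)$ ladders, so we have to avoid $\O(g^6)$
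relations. We show that each of them forces a nonzero polynomial of degree
at most three in the frames to vanish. By the Schwartz--Zippel lemma
\cite{Sc80}, such an event has probability at most $3/|\mathcal C|$, and the
lemma follows.

Points and steps are linear forms in the frames. Distinct points give
distinct forms. The steps of distinct ladders give distinct forms up to
sign, with the stated exception.

For (N1), suppose that $n-n'$ equals a step $k$ as a linear form. If
$k=z_j\nu_j$, both points belong to the frame $\nu_j$. By \eqref{eq:xi}
they lie in the same grid, so they form an edge. If $k=\zeta(\nu'-\nu)$,
then $(n,n')$ is $(\zeta\nu',\zeta\nu)$ or $(-\zeta\nu,-\zeta\nu')$, which
is an edge. Thus every relation forbidden by (N1) is a nonzero linear
equation.

For (N2), let $n\notin\Gamma$. The condition that $n$ lies on a given rail
of $\Gamma$ is the vanishing of a real function of at most three frames.
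Using $\overline\nu=R^2/\nu$, and multiplying by these frames, we turn this
function into a polynomial of degree at most three. It remains to check
that the function does not vanish identically when the frames range over
the circle of radius $R$.

If the frame of $n$ does not occur in $\Gamma$, the function depends on
that frame in a nonconstant way. Suppose next that $\Gamma$ is a grid, and
that $n$ is in the other grid of the same frame. For $m\in\Gamma$,
\[
  (n-m)\cdot k\in|k|^2\bigl(\pm\RE(2\xi/z_j)+\Z\bigr),
\]
and this is nonzero by \eqref{eq:xi}. Finally, let $\Gamma$ be a rotation
ladder. Its rails are given by $n\cdot k=\mp|k|^2/2$. By symmetry we may
assume that $n=\zeta'\nu$, and then
\[
  n\cdot k\pm\frac{|k|^2}{2}
  =\RE\left((\zeta'\mp\zeta)\,\overline\zeta\,
  (\nu\overline{\nu'}-R^2)\right).
\]
This vanishes identically only if $\zeta'=\pm\zeta$, that is, if
$n\in\Gamma$.
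\end{proof}

\subsection{The auxiliary points}

Let $\Gamma$ be a primary ladder, with step $k$, and fix $p\in P$. We
enlarge $\Gamma$ by adding to $P$ the two points
\[
  q=p+m\,ik,\qquad q'=p+m'\,ik,\qquad m,m'\in\Z .
\]
The two new rows also form a ladder $\Gamma^\perp$, with step $h=q'-q$,
whose edges are $\{q+\ell k,q'+\ell k\}$, $\ell\in I$. We call \emph{full}
the points $q$ and $q'+\ell k$, $\ell\ne0$. We call \emph{empty} the points
$q'$ and $q+\ell k$, $\ell\ne0$. Every new edge joins a full point to an
empty one.

After doing this for all the primary ladders, we add one last point $q_*$.
For each empty point $n$, we add the ladder with the single row $\{n,q_*\}$.

\begin{lemma}\label{lem:aux}
These points can be chosen so that we obtain a network, in which the steps
of the new ladders differ, up to sign, from each other and from the primary
steps.
\end{lemma}

\begin{proof}
We treat the primary ladders one at a time, and call ``old'' whatever is
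present before $\Gamma$ is treated. We show that it suffices to take
$(m,m')\in\Z^2$ outside finitely many lines.

The rails of $\Gamma$ are not rails of any other old ladder. Otherwise, by
(N2), both ladders would contain the same points on that rail. These are
either the primary points $\pm\{\zeta\nu,-\zeta\nu'\}$, or three points of
one grid, and they determine $\Gamma$. As $m$ and $m'$ vary, the new points
move along the rails of $\Gamma$. Hence, for all but finitely many values
of $m$ and $m'$, they avoid the old points and the other old rails, and the
rails of $\Gamma^\perp$ contain no old point. With $m\ne m'$, this gives
(N2).

We now check (N1), distinguishing three cases.
\begin{itemize}
\item \emph{Two old points.} Their difference is not $\pm h$, except for
finitely many values of $m'-m$. In particular, $\pm h$ is not an old step.
\item \emph{An old point and a new one.} Their difference is not an old
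step up to sign, except for finitely many values of $m$ or $m'$. If it
equals $\pm h$, then $m$ or $m'$ equals $\pm(m'-m)$ plus a constant, which
defines a line.
\item \emph{Two new points.} If they lie in different rows, their
difference is $\pm h+\ell k$ with $|\ell|\le2$. This is not an old step up
to sign, except for finitely many values of $m'-m$, and it equals $\pm h$
only for an edge of $\Gamma^\perp$. If they lie in the same row and do not
form an edge, then $\Gamma$ is a grid and their difference is $\pm2k$. This
is not $\pm h$. It is not an old step either, since the ends of a primary
row of $\Gamma$ differ by $2k$ and do not form an edge.
\end{itemize}

It remains to choose $q_*$. Let $\Lambda$ and $S$ be the sets obtained so
far. We require that $q_*$ lies on no rail, and that
$q_*\notin\Lambda\cup(\Lambda+S)$. For every empty point $n$ and every
$n'\in\Lambda\setminus\{n\}$, we also require that
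$q_*-n\notin\Lambda-\Lambda$, that $q_*-n\ne n'-q_*$, and that
\[
  (n'-n)\cdot(q_*-n)\ne0,\qquad(n'-q_*)\cdot(q_*-n)\ne0 .
\]
These conditions give (N1) and (N2), and the new steps are distinct up to
sign. They exclude finitely many points, lines and circles, which do not
cover $\Z^2$.
\end{proof}

We have no bound on the size of the auxiliary points. None is needed, since
their mass will be chosen afterwards. The final network has $\O(g^2)$ edges.

\section{An explicit orbit of the resonant system}\label{sec:orbit}

We complete the proof of Proposition~\ref{prop:orbit}. Let $\Lambda$ be the
network of Lemma~\ref{lem:aux}, and let $L$ be the number of primary
ladders. Set
\[
  \omega_r=\sqrt{(r+1)(M-r)},\qquad
  \gamma_r(t)=\binom Mr^{1/2}(\sech t)^{M-r}(\tanh t)^r .
\]
Then $\omega_{-1}=\omega_M=0$, and a direct differentiation gives
\begin{equation}\label{eq:gamma}
  \dot\gamma_r=(\sech t)\left(\omega_{r-1}\gamma_{r-1}
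  -\omega_r\gamma_{r+1}\right),\quad0\le r\le M .
\end{equation}
Similarly, the functions
\[
  \alpha(t)=\sqrt{\rho/2}\,(1-i\tanh t),\qquad
  \beta(t)=\sqrt{\rho/2}\,\sech t
\]
satisfy
\begin{equation}\label{eq:pulse}
  i\dot\alpha=(\sech t)\beta,\qquad
  i\dot\beta=(\sech t)\alpha-\beta,\qquad
  \alpha\overline\beta+\beta\overline\alpha=\rho\sech t .
\end{equation}

We now define the kernel. Let $\Gamma$ be a primary ladder with step $k$
and level $r$, let $h$ be the step of $\Gamma^\perp$, and let $n$ be an
empty point. We set
\[
  \widehat K(\pm k)=\frac{\omega_r}{\rho},\qquad
  \widehat K(\pm h)=\frac{1-\omega_r}{\rho},\qquad
  \widehat K\bigl(\pm(q_*-n)\bigr)=-\frac1\rho ,
\]
and $\widehat K=0$ elsewhere. This is consistent, because the only ladders
which share a step are two grids of the same level.

In the auxiliary rows of $\Gamma$, put $e_0=1$ and
$e_{\pm1}=1/\sigma_\Gamma$. The orbit is given by
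\[
  \ba_n(t)=\begin{cases}
  Aw_n(-i)^r\gamma_r(t)&\text{if $n$ is primary, of generation $r$},\\
  e_\ell\,\alpha(t)&\text{if $n\in\{q+\ell k,q'+\ell k\}$ is full},\\
  e_\ell\,\beta(t)&\text{if $n\in\{q+\ell k,q'+\ell k\}$ is empty},\\
  \sqrt\rho\,e^{iL\tanh t}&\text{if $n=q_*$}.
  \end{cases}
\]
Let us check \eqref{eq:net}.

\smallbreak\noindent{\bf The currents.}
Consider a primary ladder $\Gamma$ of level $r$. A primary edge contributes
$\mp iA^2w_nw_{n'}\gamma_r\gamma_{r+1}$ to the current, according to whether
the generation increases or decreases along it. By (W2), these
contributions cancel. Only the two auxiliary rows remain, and by
\eqref{eq:pulse} every current of $\Gamma$ equals
\[
  \frac{\alpha\overline\beta+\beta\overline\alpha}{\sigma_\Gamma}
  =\frac{\rho\sech t}{\sigma_\Gamma}.
\]
Since $\sum_{\ell\ne0}e_\ell^2=1$, the current of $\Gamma^\perp$ equals
$\rho\sech t$.

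\smallbreak\noindent{\bf Primary points.}
On a primary edge of level $r$, we have
$\widehat KJ=\omega_r\sech t/\sigma_\Gamma$. In view of (W1), the right
hand side of \eqref{eq:net} at a point of generation $r$ is
\[
  Aw_n(\sech t)\left((-i)^{r-1}\omega_{r-1}\gamma_{r-1}
  +(-i)^{r+1}\omega_r\gamma_{r+1}\right).
\]
This equals $i\dot\ba_n$, by \eqref{eq:gamma}.

\smallbreak\noindent{\bf Auxiliary points.}
For $\ell\in I$, the sum of $e_{\ell'}/\sigma_\Gamma$ over
$\ell'=\ell\pm1\in I$ equals $e_\ell$. At a full point, the edges of
$\Gamma$ therefore contribute $\omega_r(\sech t)e_\ell\beta$, and the edge
of $\Gamma^\perp$ contributes $(1-\omega_r)(\sech t)e_\ell\beta$. The sum is
$(\sech t)e_\ell\beta$. At an empty point, we find $(\sech t)e_\ell\alpha$
in the same way, and the edge leading to $q_*$ adds
$-\rho^{-1}|\ba_{q_*}|^2e_\ell\beta=-e_\ell\beta$. Both equations follow
from \eqref{eq:pulse}. The empty points of each primary ladder have total
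mass $2\beta^2=\rho\sech^2t$. So the equation at $q_*$ reads
$i\dot\ba_{q_*}=-L(\sech^2t)\ba_{q_*}$, and it is satisfied.

\smallbreak\noindent{\bf Initial and final states.}
At $t=0$, the only occupied primary points are those of generation $0$.
They form the set $\Lambda_0=\{(\pm\xi+5i^l)\nu_0\}$, and have weight $1$.
The auxiliary amplitudes are proportional to $\sqrt\rho$.

As $t\to+\infty$, we have $\ba(t)=\ba(\infty)+\O(e^{-t})$. The limit is
carried by the generation $M$, the full points and $q_*$. No edge joins two
of these points, so $\ba(\infty)$ is a free state by (N1). We take for
$n_*$ a corner in the frame $\nu_{g-1}$. Its weight is $2^{-g/2}$, and
$|n_*|\ge(5\cdot2^{g/2}-\sqrt5)R\ge2^{1+g/2}$.
Proposition~\ref{prop:orbit} is proved.

\section{Estimates on the half-line}\label{sec:halfline}

Let $f$ be a free state for a finite kernel $K$. Then $\F_K(t,f)=0$, and
\[
  D\F_K(t,f)b=-ie^{-it\Delta}\left[\left(K\ast
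  2\RE\bigl(\overline{e^{it\Delta}f}\,e^{it\Delta}b\bigr)\right)
  e^{it\Delta}f\right].
\]
Let $\Pi$ be the projection onto the finitely many frequencies in
$\spec f+\spec K$. The above formula shows that
\begin{equation}\label{eq:finiterank}
  D\F_K(t,f)=\Pi\,D\F_K(t,f)\,\Pi .
\end{equation}
The same identity holds for $D\Res_K(f)$. We can thus use the following
form of the strong stable manifold theorem.

\begin{lemma}\label{lem:persist}
Let $X$ be a Banach space. Let $G(t,b)$ be a polynomial in $b\in X$, with
values in $X$, whose multilinear coefficients are uniformly bounded and
strongly continuous in $t\ge0$. Assume that $G(t,0)=0$, and that
$B(t)=DG(t,0)$ is periodic and satisfies $B=\Pi B\Pi$ for some bounded
projection $\Pi$ of finite rank. Let $b_*$ solve $\dot b_*=G(t,b_*)$, with
$\|b_*(t)\|=\O(e^{-\lambda t})$, $\lambda>0$.

Then there exist $\mu\in(0,\lambda)$ and $\eta_0,C>0$ with the following
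property. Let $H(t,b)$ be continuous, with $H(t,0)=0$. Suppose that
$H(t,\cdot)$ is $\eta$-Lipschitz on the ball of radius
$1+\sup_t\|b_*(t)\|$, for all $t$, with $\eta\le\eta_0$. Then
$\dot b=G(t,b)+H(t,b)$ has a solution such that
\[
  \|b(t)-b_*(t)\|\le C\eta e^{-\mu t},\quad\forall t\ge0 .
\]
\end{lemma}

\begin{proof}
Choose $\mu\in(0,\lambda)$ such that $-\mu$ is not the real part of a
Floquet exponent of $B$ on the range of $\Pi$. For continuous functions on
$[T,\infty)$, set $\|w\|_\mu=\sup_{t\ge T}e^{\mu t}\|w(t)\|$.

The operator $\partial_t-B$ has a bounded right inverse for this norm. On
$\ker\Pi$, we integrate from $+\infty$. On the range of $\Pi$, Floquet's
theorem reduces us to constant coefficients. We then integrate from $T$ the
components whose exponent has real part less than $-\mu$, and from
$+\infty$ the other ones. By translation, the bound is the same for all
multiples $T$ of the period.

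Let $B_*(t)=DG(t,b_*(t))$. Since $\|B_*(t)-B(t)\|\to0$, a Neumann series
yields a bounded right inverse of $\partial_t-B_*$ on $[T,\infty)$, for $T$
large. Solving the linear equation backward on $[0,T]$, we obtain a bounded
right inverse $\mathcal T$ on $[0,\infty)$. We seek $b=b_*+w$, with
\[
  w=\mathcal T\bigl[G(t,b_*+w)-G(t,b_*)-B_*w+H(t,b_*+w)\bigr].
\]
On the ball $\|w\|_\mu\le\theta\le1$, the right hand side has Lipschitz
constant at most $C(\theta+\eta)$. At $w=0$, its norm is at most
$C\eta\|b_*\|_\mu$. The contraction principle applies for $\theta$ and
$\eta$ small, and yields $\|w\|_\mu\le C\eta$.
\end{proof}

We infer an averaging result which is uniform in time.

\begin{lemma}\label{lem:average}
Let $K$ be a finite kernel, $N\ge0$ be an integer, and $\Sigma\subset\Z^d$
satisfy $\Sigma+\spec K\subset\Sigma$. Let $\ba$ be a solution to
\eqref{eq:res} with spectrum in $\Sigma$, which converges exponentially in
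$H^N$ to a free state $f$. There exist $C,\mu>0$ such that for all small
$c>0$, the equation $\dot v=\F_{cK}(t,v)$ has a solution with spectrum in
$\Sigma$ satisfying
\[
  \|v(t)-\ba(ct)\|_{H^N}\le Cce^{-\mu ct},\quad\forall t\ge0 .
\]
\end{lemma}

\begin{proof}
We work in the space $X$ of the $H^N$ functions with spectrum in $\Sigma$,
which is preserved by $\F_K$. The map
\[
  \Phi(t,b)=\int_0^t\bigl(\F_K(t',b)-\Res_K(b)\bigr)dt'
\]
is cubic in $b$ and periodic in $t$, and $\Phi(t,f)=0$. The function
$v=b+c\Phi(t,b)$ solves $\dot v=c\F_K(t,v)$ as soon as
\begin{align*}
  \dot b&=c\,(1+cD\Phi(t,b))^{-1}
  \bigl[\Res_K(b)+\F_K(t,b+c\Phi(t,b))-\F_K(t,b)\bigr]\\
  &=:c\bigl[\Res_K(b)+H_c(t,b)\bigr].
\end{align*}
We have $H_c(t,f)=0$, and $H_c(t,\cdot)$ is $\O(c)$-Lipschitz on bounded
sets, uniformly in $t$. In the time variable $ct$, and in view of
\eqref{eq:finiterank}, Lemma~\ref{lem:persist} applies with
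$G=\Res_K(f+\cdot)$ and $b_*=\ba-f$. It yields a solution with
$\|b(t)-\ba(ct)\|_{H^N}\le Cce^{-\mu ct}$. We conclude since
$\|v-b\|_{H^N}\le Cc\|b-f\|_{H^N}$.
\end{proof}

The last lemma recovers regularity from the limit at infinity.

\begin{lemma}\label{lem:linear}
Let $W\in L^1(\R_+;C^N(\T^d))$ be real-valued, and $\psi\in L^1(\R_+;H^N)$.
Let $b\in C(\R_+;L^2)$ solve
\[
  i\dot b=e^{-it\Delta}We^{it\Delta}b+\psi,
\]
and suppose that $b(t)$ converges in $L^2$ to some $b_\infty\in H^N$. Then,
with $\Theta(t)=C_N\int_0^t\|W(t')\|_{C^N}dt'$,
\[
  \|b(0)\|_{H^N}\le e^{\Theta(\infty)}\|b_\infty\|_{H^N}
  +\int_0^\infty e^{\Theta(t)}\|\psi(t)\|_{H^N}dt .
\]
\end{lemma}

\begin{proof}
The propagator $U(0,t)$ of the homogeneous equation is unitary on $L^2$.
By Gronwall's lemma, its norm on $H^N$ is at most $e^{\Theta(t)}$. From
Duhamel's formula, $b(0)$ is the limit in $L^2$, as $T\to\infty$, of
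\[
  U(0,T)b_\infty+i\int_0^TU(0,t)\psi(t)dt .
\]
The estimate follows by lower semicontinuity of the $H^N$ norm.
\end{proof}

\section{The inductive step}\label{sec:step}

For a finite kernel $K$, let $\mathcal A(K)$ be the set of the solutions to
\eqref{eq:a} which converge exponentially in $L^2$ to a free state as
$t\to+\infty$. For such a solution, the potential $K\ast|e^{it\Delta}a|^2$
decays exponentially in every $C^N$. Applying Lemma~\ref{lem:linear} from
any initial time, we see that $a(t)$ is bounded in every $H^N$ for $t\ge0$.

\begin{proposition}\label{prop:step}
Let $d\ge2$, $K$ be a finite kernel, and $a^1,\dots,a^J\in\mathcal A(K)$,
with limits $f^1,\dots,f^J$. Let $N\ge1$ be an integer, and let $\eps$ and
$(\eps_k)_{k\in\Z^d}$ be positive. There exist a finite kernel $K'$ with
$|\widehat{K'}(k)-\widehat K(k)|\le\eps_k$ for all $k$, a trigonometric
polynomial $\varphi$, and $\tilde a^1,\dots,\tilde a^J\in\mathcal A(K')$,
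such that for all $j$:
\begin{enumerate}
\item $\tilde a^j$ converges to $f^j+\varphi$, and
$\spec\varphi\cap\spec f^j=\emptyset$;
\item $\|\varphi\|_{H^{1+1/N}}\ge N$;
\item $\|\tilde a^j(0)-a^j(0)\|_{H^N}\le\eps$ and
$\sup_{t\ge0}\|\tilde a^j(t)-a^j(t)\|_{L^2}\le\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose successively a small $\delta\in(0,1)$, a large $g$, a small
$\rho$, and a small $c$. Constants denoted by $C_0$ depend only on $K$, $N$
and $a^1,\dots,a^J$. Constants denoted by $C_1$ may also depend on $\delta$,
$g$ and $\rho$, but not on $c$. We write $a,f$ for any of the pairs
$a^j,f^j$.

\smallbreak\noindent{\bf First step: separation in frequency.}
Let $F=\bigcup_j\spec f^j$. Fix $p_0\in\Z^d$ outside $F\cup(F+\spec K)$,
and an integer $Q$ larger than $|n-n'|+|k|$ for all $n,n'\in F\cup\{p_0\}$
and $k\in\spec K\cup\{0\}$. The points of $F\cup\{p_0\}$ are then distinct
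modulo $Q$. Set
\[
  \Sigma=(\spec f\cup\{p_0\})+Q\Z^d .
\]
Since $f$ is free, $(\Sigma-\Sigma)\cap\spec K=\emptyset$. Hence
\begin{equation}\label{eq:invisible}
  K\ast|v|^2=0\quad\text{for every $v\in L^2$ with spectrum in }\Sigma .
\end{equation}

\smallbreak\noindent{\bf Second step: insertion of a resonant orbit.}
We identify $\Z^2$ with $\Z^2\times\{0\}\subset\Z^d$, and apply
Proposition~\ref{prop:orbit}. We can find $p\in p_0+Q\Z^2$, with
$|p|\le C_0g^2$, such that
\begin{equation}\label{eq:p}
  (n-p-Qm)\cdot k\ne0\quad\text{for }n\in F,\ k\in S,\ m,m+k\in\Lambda .
\end{equation}
Indeed, \eqref{eq:p} excludes at most $C_0g^2$ lines, and these cannot
cover a square grid with more than $C_0g^2$ points on each side.

Let $K^\flat$ and $\ba$ be the kernel and the orbit given by
Proposition~\ref{prop:orbit}. Set
\[
  K_1(x)=K^\flat(Qx_1,Qx_2),\qquad
  \bb(t)=\sum_{m\in\Lambda}\ba_m(t)e^{i(p+Qm)\cdot x},\qquad
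  \varphi=\bb(\infty).
\]
Then $f+\bb$ solves the resonant system for $K_1$. To see this, consider a
nonzero term in \eqref{eq:res}. The frequencies $m$ and $m+k$ are distinct
and congruent modulo $Q$, so both belong to $p+Q\Lambda$. By \eqref{eq:p},
the third frequency $n-k$ is not in $F$. Thus only $\bb$ contributes, and
the resonance condition is invariant under $m\mapsto p+Qm$. Likewise,
$f+\varphi$ is a free state for $K_1$. It is also free for $K$, since its
spectrum lies in $\Sigma$.

We take $A=\frac16\delta\langle|p|+8QR\rangle^{-2N}$, so that
$A\ge\delta e^{-C_0\sqrt g}$. For $g$ large, $|p+Qn_*|\ge2^{g/2}$, hence
\[
  \|\varphi\|_{H^{1+1/N}}\ge A2^{g/(2N)}
  \ge\delta e^{-C_0\sqrt g}\,2^{g/(2N)}\ge N .
\]
We fix such a $g$, and then $\rho$ so small that
$\|\bb(0)\|_{H^{2N}}\le\delta$. By conservation of mass,
$\|\bb(t)\|_{L^2}\le\delta$ for all $t$.

\smallbreak\noindent{\bf Third step: an exact solution.}
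Let $K'=K+cK_1$. For $c$ small, $|\widehat{K'}-\widehat K|\le\eps_k$ and
$c\|K_1\|_{C^{2N}}\le\delta$. Lemma~\ref{lem:average} yields a solution $v$
for the kernel $cK_1$, with spectrum in $\Sigma$, which converges
exponentially to $f+\varphi$, and such that
\begin{equation}\label{eq:v}
  \sup_{t\ge0}\|v(t)-f-\bb(ct)\|_{H^{2N}}\le C_1c .
\end{equation}
By \eqref{eq:invisible}, $v$ also solves \eqref{eq:a} for the kernel $K'$.
For $c$ small,
\begin{equation}\label{eq:v2}
  \|v(0)-f\|_{H^{2N}}\le2\delta,\qquad
  \sup_{t\ge0}\|v(t)-f\|_{L^2}\le2\delta .
\end{equation}

\smallbreak\noindent{\bf Fourth step: restoring the previous solution.}
We apply Lemma~\ref{lem:persist} in $X=L^2$, with $b_*=a-f$ and
\[
  G(t,b)=\F_K(t,f+b),\qquad
  H(t,b)=\F_{K'}(t,v+b)-\F_{K'}(t,v)-G(t,b).
\]
The constants $\mu,\eta_0,C$ in that lemma depend only on $K$ and $a$. We
have $H(t,0)=0$, and
\[
  DH(t,b)=cD\F_{K_1}(t,v+b)+D\F_K(t,v+b)-D\F_K(t,f+b).
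\]
By \eqref{eq:trilinear} and \eqref{eq:v2}, this has norm at most $C_0\delta$
on the relevant ball. For $\delta$ small, we obtain $b$ such that
$\tilde a=v+b$ solves \eqref{eq:a} for the kernel $K'$, and
\begin{equation}\label{eq:b}
  \|b(t)-b_*(t)\|_{L^2}\le C_0\delta e^{-\mu t},\qquad
  \|b(t)\|_{L^2}\le C_0e^{-\mu t}.
\end{equation}
Thus $\tilde a\in\mathcal A(K')$, with limit $f+\varphi$. Since
$\tilde a-a=(v-f)+(b-b_*)$, we have
$\sup_{t\ge0}\|\tilde a(t)-a(t)\|_{L^2}\le C_0\delta$.

\smallbreak\noindent{\bf Fifth step: the initial datum in $H^N$.}
The function $v$ becomes large in $H^{2N}$, but only for times of order
$1/c$, when $b$ is already negligible. To use this, introduce
\[
  W=K'\ast|e^{it\Delta}\tilde a|^2,\qquad
  W_v=K'\ast|e^{it\Delta}v|^2=cK_1\ast|e^{it\Delta}v|^2 .
\]
Both potentials decay exponentially in $C^{2N}$, and
\[
  i\dot b=e^{-it\Delta}We^{it\Delta}b+e^{-it\Delta}(W-W_v)e^{it\Delta}v .
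\]
We have $\|W_v(t)\|_{C^{2N}}\le C_1c$, and \eqref{eq:b} gives
$\|W(t)-W_v(t)\|_{C^{2N}}\le C_0e^{-\mu t}$. Lemma~\ref{lem:linear}, with
$b_\infty=0$ and $\Theta(t)\le C_0+C_1ct$, yields
\[
  \|b(0)\|_{H^{2N}}\le
  C_0\int_0^\infty e^{(C_1c-\mu)t}\|v(t)\|_{H^{2N}}dt .
\]
By \eqref{eq:v}, $\|v(t)\|_{H^{2N}}\le C_1$. For fixed $t$, this norm tends
to $\|f+\bb(0)\|_{H^{2N}}\le C_0$ as $c\to0$. By dominated convergence,
$\|b(0)\|_{H^{2N}}\le C_0$ for $c$ small. We also have
$\|b_*(0)\|_{H^{2N}}\le C_0$. Interpolating with \eqref{eq:b}, and using
\eqref{eq:v2}, we get
\[
  \|\tilde a(0)-a(0)\|_{H^N}\le
  \|v(0)-f\|_{H^N}+\|b(0)-b_*(0)\|_{H^N}\le C_0\sqrt\delta .
\]
It suffices to choose $\delta$ small at the beginning, and to take the same
$c$ for the finitely many values of $j$.
\end{proof}

\section{Passing to the limit}\label{sec:end}

\subsection{Proof of Theorem~\ref{theo:main}}

We may assume that $K_0$ has zero mean, and that $\eps_k\le e^{-|k|^2}$.
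Let $(f^j)_{j\ge1}$ be a sequence in which each plane wave with amplitude
in $\mathbf Q+i\mathbf Q$ occurs infinitely many times.

We construct finite kernels $K_l$, and solutions $a_l^j\in\mathcal A(K_l)$
for $1\le j\le l$, by induction on $l\ge1$. At stage $l$, we add the
constant solution $a_{l-1}^l\equiv f^l$ to the family
$a_{l-1}^1,\dots,a_{l-1}^{l-1}$. We then apply Proposition~\ref{prop:step}
to $K_{l-1}$, with $N=l$, $\eps=2^{-l}$ and the bounds $2^{-l}\eps_k$. This
defines $K_l$, $\varphi_l$ and $a_l^j$. The limit of $a^j_l$ as
$t\to+\infty$ is
\[
  f_l^j=f^j+\varphi_j+\dots+\varphi_l,
\]
and the terms in this sum have pairwise disjoint spectra.

The kernels $K_l$ converge in $C^\infty$ to a real, even kernel $K$, with
$|\widehat K(k)-\widehat K_0(k)|\le\eps_k$. In particular, $K$ is real
analytic. Fix $j$. As $l\to\infty$, the functions $a_l^j$ converge in
$L^2$, uniformly for $t\ge0$, to some $a^j$. Then $u=e^{it\Delta}a^j$
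solves \eqref{eq:hartree}. The data $a^j_l(0)$ converge in every $H^N$, so
$u_0=u(0)$ is smooth, and
\[
  \|u_0-f^j\|_{H^j}\le\sum_{l\ge j}2^{-l}=2^{1-j}.
\]
As $j$ varies, these data accumulate at every plane wave in $C^\infty$.

By uniform convergence, $f_l^j$ has a limit $u_+$ in $L^2$, and
$a^j(t)\to u_+$ in $L^2$ as $t\to+\infty$. Let $s>1$. The spectra being
disjoint, we have
\[
  \|u_+\|_{H^s}\ge\|\varphi_l\|_{H^{1+1/l}}\ge l
\]
for all large $l$. So $u_+\notin H^s$, and \eqref{eq:growth} follows from
Fatou's lemma.

It remains to prove \eqref{eq:scatt}. Let $E_l$ be the energy of
$e^{it\Delta}a^j_l$ for the kernel $K_l$, and $E$ be the energy of $u$.
Since $a_l^j$ is bounded in $H^2$, it converges to $f_l^j$ in $H^1$. Its
potential tends to zero, so $E_l=\|\nabla f_l^j\|_{L^2}^2$. The data and the
kernels converge in $C^\infty$, hence $E_l\to E$. By monotone convergence,
$u_+\in H^1$ and $\|\nabla u_+\|_{L^2}^2=E$.

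Letting $l\to\infty$ in $K_l\ast|e^{it\Delta}f_l^j|^2=0$, we find
$K\ast|e^{it\Delta}u_+|^2=0$. Therefore $K\ast|u(t)|^2\to0$ uniformly on
$\T^d$, and the conservation of energy yields
\[
  \lim_{t\to+\infty}\|\nabla a^j(t)\|_{L^2}^2=E=\|\nabla u_+\|_{L^2}^2 .
\]
Together with the convergence in $L^2$, this implies $a^j(t)\to u_+$ in
$H^1$. The proof of Theorem~\ref{theo:main} is complete.

\subsection{Proof of Corollary~\ref{cor:generic}}

For $j,N\ge1$, let $\mathcal O_{j,N}$ be the set of the kernels satisfying
Assumption~\ref{hyp:K} for which there exist a smooth $u_0$ and a time
$T>0$ with
\[
  \|u_0-f^j\|_{H^N}<\frac1N,\qquad\|u(T)\|_{H^{1+1/N}}>N .
\]
For fixed $u_0$ and $T$, the map $K\mapsto u(T)$ is continuous with values
in $L^2$, by \eqref{eq:trilinear} and Gronwall's lemma. Sobolev norms are
lower semicontinuous on $L^2$, so $\mathcal O_{j,N}$ is open. It is dense by
Theorem~\ref{theo:main}. By Baire's theorem, the intersection of these sets
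is a dense $G_\delta$, and its elements have the required property.

\end{document}
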